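# Stein and Weinstein structures have the same weak homotopy type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Cieliebak and Eliashberg that, on a compact manifold with boundary, the map from Stein structures to Weinstein structures is a weak homotopy equivalence. We also prove the version in which the functions have arbitrary critical points.

## 1. Introduction

Let W be a compact 2n-manifold with boundary. Let 𝓕 be the convex set of smooth functions that attain their maximum exactly on ∂W and have no critical points on ∂W. Let 𝓕_iso ⊂ 𝓕 consist of the functions with isolated critical points. Let 𝓕_gM ⊂ 𝓕_iso consist of the *generalized Morse* functions, whose critical points are nondegenerate or of birth–death type. All spaces carry the C^∞ topology.

For an almost complex structure J and a function φ, put

$$\mathcal L_J\varphi(v)=-d(d\varphi\circ J)(v,Jv).$$

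The function φ is *J-convex* if this is positive for all v ≠ 0. For 𝓖 ⊂ 𝓕, let Stein(𝓖) be the space of pairs (φ,J) with φ ∈ 𝓖, J integrable, and φ J-convex.

Following [CE], let Wein_CE be the space of triples (ω,X,φ), where ω is symplectic, L_Xω = ω, φ ∈ 𝓕_gM, and

$$d\varphi(X)\ge\delta(|X|^2+|d\varphi|^2)\quad\text{for some }\delta>0.\tag{1}$$

A Stein structure determines such a triple: ω = −d(dφ∘J), and X is the gradient of φ for the metric g = ω(·,J·).

**Theorem 1.** *The map Stein(𝓕_gM) → Wein_CE is a weak homotopy equivalence.*

This is Conjecture 1.4 of [CE].

To allow arbitrary critical points, Cieliebak [Ci] replaced (1) by the condition dφ = g(X,·). Here g is a *positive* bilinear tensor field: g(v,v) > 0 for v ≠ 0, with no symmetry required. Let Wein(𝓖) be the space of such quadruples (ω,X,φ,g) with φ ∈ 𝓖. As in the treatment of families in [AEN, §2], the tensor g is part of the data.

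**Theorem 2.** *Let 𝓖 be either 𝓕, or any subset of 𝓕_iso that is invariant under φ ↦ γ∘φ for smooth γ with γ′ > 0. Then Stein(𝓖) → Wein(𝓖) is a weak homotopy equivalence.*

With this convention on g, the case 𝓖 = 𝓕 is the conjecture as restated in [Ci]. Both maps are Diff(W)-equivariant, so they also induce weak equivalences of the homotopy quotients by Diff(W).

**Previous results.** Building on [El], Cieliebak and Eliashberg proved that the map is bijective on π₀ and surjective on π₁ ([CE, Theorem 1.1]; see also [CE2, Ci]). They also treated higher-dimensional families that share one fixed generalized Morse function. They proposed to deduce the conjecture from a conjectural homotopy lifting property, which we neither use nor prove. Cieliebak [Ci] showed that small deformations of the function lift to Weinstein structures. To my knowledge, injectivity on π₁ and bijectivity on π_k for all k ≥ 2 are new.

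**Method.** We use the principle that strict plurisubharmonicity is stable, so one barrier function serves all nearby structures. It enters three times.

- Together with a lemma of Weiss, it reduces the problem to one fixed, possibly degenerate, function (§3). No bifurcation analysis is needed.
- Thin tubes around a totally real disc form a tame Stein family, as studied by Forstnerič and Lárusson [FL]. This supplies holomorphic coordinates that depend continuously on parameters (Lemma 5).
- A barrier with a pole along a Lagrangian disc is glued in by a regularised maximum, which lets us pass an arbitrary isolated critical point (Lemma 6 and §5). A similar gluing, with a pole along a hypersurface, appears in [FL, §4].

The induction over critical levels follows the scheme of [El, CE], and inequality (6) below is a form of Struwe's inequality from [CE, Chapter 4]. The existence and deformation theorems of [CE] are not used.

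## 2. Tools

Besides standard differential topology and complex analysis, we use the following results.

**(Q1)** [We, Lemma 2.2]. A Serre microfibration with weakly contractible fibres is a Serre fibration. (A *microfibration* lifts homotopies of discs on some initial time interval.)

**(Q2)** [FS, Theorem 5.5 and Corollary 6.4]; see conditions (b) and (d) in [FL, §1]. Let J_u be a continuous family of smooth complex structures on a manifold Ω, parametrised by a closed disc, with a common J_u-convex exhaustion function. Then the family is a tame Stein family. Consequently every J_{u₀}-holomorphic function extends, for u near u₀, to a continuous family of J_u-holomorphic functions. By interior elliptic estimates, this family is continuous in C^∞_loc.

**(Q3)** [RS]. A smooth function on a totally real submanifold of a complex manifold can be C¹-approximated on compact sets by functions holomorphic near the submanifold.

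**(Q4)** (Sévennec; see [AL, Chapter II]). Let J\* be a linear complex structure compatible with ω. The map J ↦ S(J) = (J+J\*)⁻¹(J−J\*) is a diffeomorphism from the set of ω-tame complex structures onto the open unit ball of J\*-antilinear endomorphisms.

**(Q5)** [Ci, Lemma 2]. For φ ∈ 𝓕_gM, condition (1) holds if and only if dφ = g(X,·) for some positive g.

In local coordinates,

$$\mathcal L_J\varphi(v)=D^2\varphi(v,v)+D^2\varphi(Jv,Jv)+d\varphi\big((D_{Jv}J)v-(D_vJ)Jv\big).\tag{2}$$

Hence

$$\mathcal L_J(\gamma\circ\varphi)(v)=\gamma'\,\mathcal L_J\varphi(v)+\gamma''\big(d\varphi(v)^2+d\varphi(Jv)^2\big).\tag{3}$$

We often use the following elementary fact.

**(C)** If a and b are continuous on a compact space, b ≥ 0, and a > 0 where b = 0, then a + Mb > 0 for large M.

Call φ *level-convex* for J at a point if ℒ_Jφ(v) > 0 for all v ≠ 0 there with dφ(v) = dφ(Jv) = 0. This condition is invariant under φ ↦ γ∘φ with γ′ > 0. By (3) and (C), on compact sets and in compact families it is equivalent to J-convexity of e^{Kφ} for large K. It is an open condition on the 1-jet of J and the 2-jet of φ.

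For every η > 0 there is a *logarithmic cutoff* τ: [0,∞) → [0,1]. This is a smooth function with τ = 1 near 0, τ = 0 on [η,∞), and s|τ′(s)| + s²|τ″(s)| ≤ η.

If a real endomorphism B has no real eigenvalues, let Π(B) be the complex structure that acts as i on the generalized eigenspaces with eigenvalues in the upper half plane. It depends smoothly on B, commutes with B, and equals B if B² = −1.

Throughout, D is a closed disc of any dimension k ≥ 0. An inclusion Y₀ ⊂ Y is a weak equivalence if and only if every map (D,∂D) → (Y,Y₀) is homotopic, as a map of pairs, to a map into Y₀. After a radial reparametrisation we may assume that a neighbourhood of ∂D is mapped into Y₀.

## 3. Reduction to a fixed function

For a field B of endomorphisms of TW, put λ_B = −dφ∘B and ω_B = dλ_B. As in [Ci], the formula g(v,w) = ω(B⁻¹w,v) identifies Wein(𝓖) with the space of pairs (φ,B) such that

$$\omega_B(v,Bv)>0\quad\text{for all }v\neq0.\tag{4}$$

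Here ω = ω_B and i_Xω = λ_B. The map of Theorem 2 becomes the inclusion of the pairs in which B is an integrable complex structure.

We will prove two statements about a fixed φ ∈ 𝓕_iso. Let 𝒜(φ) be the space of almost complex structures for which φ is level-convex on W.

**Proposition A.** *The inclusion of the integrable structures into 𝒜(φ) is a weak equivalence.*

**Proposition B.** *The inclusion of the solutions of (4) with B² = −1 into the space of all solutions of (4) is a weak equivalence.*

The next lemma lets the function vary.

**Lemma 3.** *Let Y₀ ⊂ Y be spaces, let O ⊂ 𝓖×Y be open, and put O₀ = O ∩ (𝓖×Y₀). If the inclusion of fibres O₀(φ) ⊂ O(φ) is a weak equivalence for every φ ∈ 𝓖, then so is O₀ ⊂ O.*

*Proof.* Let u ↦ (φ_u,y_u) be a map (D,∂D) → (O,O₀). Let E be the space of pairs (u,γ), where γ is a path in O(φ_u) from y_u to a point of Y₀. The fibres of E → D are homotopy fibres of the inclusions O₀(φ_u) ⊂ O(φ_u), so they are weakly contractible.

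The map E → D is a microfibration. Indeed, let u(a,s) be a homotopy, with a in a disc, and let γ_a lift u(a,0). Extend γ_a to [−s,1] by t ↦ y_{u(a,−t)} for t ≤ 0, and rescale the interval to [0,1]. This path runs from y_{u(a,s)} to Y₀. By compactness and openness of O, it lies in O(φ_{u(a,s)}) for all a and all small s.

By (Q1), the section over ∂D given by constant paths extends over D. This section is the required homotopy. ∎

**Proof of Theorem 2, assuming Propositions A and B.** First let 𝓖 ⊂ 𝓕_iso. Let **A** and **A**′ be the spaces of pairs (φ,J) with φ ∈ 𝓖, J almost complex, and φ respectively J-convex or level-convex. Let **S** = Stein(𝓖) and **S**′ be their subspaces where J is integrable.

The homotopy (e^{κφ}−1)/κ, 0 ≤ κ ≤ K, applied to compact families, shows that **S** ⊂ **S**′ and **A** ⊂ **A**′ are weak equivalences. By Lemma 3 and Proposition A, so is **S**′ ⊂ **A**′, and hence so is **S** ⊂ **A**. By Lemma 3 and Proposition B, so is **A** ⊂ Wein(𝓖).

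Now let 𝓖 = 𝓕, and let (φ_u,B_u) be a map (D,∂D) → (Wein(𝓕), Stein(𝓕)). A C²-small linear deformation of the φ_u in 𝓕, with B_u fixed, is a homotopy of pairs. So it suffices to approximate φ_u by a family in 𝓕_iso.

Embed W in a Euclidean space so that its interior is real analytic. Take a cutoff χ, supported in the interior and equal to 1 on an open set containing all critical points of all φ_u. Replace φ_u by

$$(1-\chi)\varphi_u+\chi(P_u+Q).$$

Here P_u is a smooth family of polynomials that is C²-close to φ_u, and Q is a small polynomial of degree at most d. All critical points remain in that open set.

For d large, the polynomials Q realise all 1-jets at any k+2 distinct points. Having k+2 distinct critical points with a common value imposes 2n(k+2)+k+1 conditions. The parameter u and these points make up only 2n(k+2)+k variables. By Sard's theorem, for almost every Q this happens for no u. An analytic function has finitely many critical values on a compact set, so every perturbed function has finitely many critical points. ∎

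## 4. Three local lemmas

Fix φ ∈ 𝓕_iso, a continuous family J_u ∈ 𝒜(φ) with u ∈ D, and coordinates z centred at a critical point p.

**Lemma 4.** *Let Γ_{u,t}, t ∈ [0,1], be local diffeomorphisms fixing p, smooth in (t,z) and continuous in u, with Γ_{u,0} = id. Suppose that φ is convex at p for the pullback of J_u by each Γ_{u,t}. Then there are isotopies G_{u,t} of W, supported in an arbitrarily small ball about p, with G_{u,0} = id and G_{u,t} = Γ_{u,t} near p, such that the pullbacks of J_u by G_{u,t} lie in 𝒜(φ).*

*Proof.* Put G_{u,t}(z) = Γ_{u,s}(z) with s = tτ(|z|). For 0 < |z| ≤ η,

$$DG_{u,t}=D\Gamma_{u,s}(0)+O(\eta),\qquad D^2G_{u,t}=O(\eta/|z|).$$

For small η, the map G_{u,t} is thus a local diffeomorphism of ℝ^{2n} equal to the identity outside a ball. Hence it is a diffeomorphism.

On this ball the pulled-back structure differs from $(\Gamma_{u,s}^*J_u)(p)$ by O(η), and its derivative is O(η/|z|). Since dφ = O(|z|), formula (2) shows that the Levi form of φ is within O(η) of a compact family of positive definite forms. ∎

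Write z = (x,y) ∈ ℝⁿ×ℝⁿ, r = |y|, and L_s = {y = 0, |x| ≤ s}. Call the chart *adapted* if it contains {|x| ≤ 3R, r ≤ R}, lies in the interior of W, contains no other critical point, and satisfies

$$\varphi=f(x)+r^2,\qquad d\varphi\circ J_u=0\ \text{ on }TL_{3R}\ \text{ for all }u.\tag{5}$$

Then the form −d(de^{Kφ}∘J_u), which tames J_u for large K, vanishes on L_{3R}. So L_{3R} is totally real, and by (2) the function r² is J_u-convex along it. The next two lemmas assume an adapted chart.

**Lemma 5 (integrability near the disc).** *Let Λ ⊂ D×W be closed, and suppose that the family is integrable on an open neighbourhood 𝒪 of Λ. Then J_u can be deformed in 𝒜(φ), keeping it fixed near Λ and at all points of L_{3R}, to a family that is also integrable near D×L_R.*

*Proof.* Put A = Λ ∩ (D×L_{2R}). Subscripts u denote slices.

*Coordinates.* We construct a continuous family of smooth maps F_u from a neighbourhood of L_{2R} to ℂⁿ such that:

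- (a) dF_u is J_u-complex linear at the points of L_{2R};
- (b) ‖∂_xF_u − Id‖ < 1 on L_{2R}, in the operator norm on ℂⁿ;
- (c) F_u is J_u-holomorphic on a neighbourhood 𝒩 of A in D×W.

These conditions are convex. By a partition of unity in u, it suffices to work near one parameter u₀.

Every smooth map e: L_{3R} → ℂⁿ has a unique extension E_u(e) that is affine in y and has complex linear differential along L_{3R}. If A_{u₀} is empty, take F_u = E_u(x).

Otherwise let Σ = 𝒪_{u₀} ∩ {y = 0, |x| < 3R}. Choose a cutoff χ(x) with compact support in Σ, equal to 1 near A_{u₀}. By (Q3), there is a J_{u₀}-holomorphic map G near Σ whose restriction to Σ is as C¹-close to x on supp χ as we wish.

Choose a smooth function ζ(x) ≥ 0 that vanishes on supp χ, with {ζ ≤ 1} a compact subset of Σ. Put

$$\varrho=r^2+\varepsilon(\zeta(x)-1),\qquad\Omega=\{\varrho<0\}.$$

Take ε small and then u near u₀. The closure of Ω lies in 𝒪_u and in the domain of G, and ϱ is J_u-convex on it. So −log(−ϱ) is a common J_u-convex exhaustion of Ω. By (Q2), G extends to a continuous family of J_u-holomorphic maps G_u on Ω.

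Put e_u(x) = x + χ(x)(G_u(x,0) − x). Choose a cutoff χ₁(x), equal to 1 near A_{u₀} and supported in the interior of {χ = 1}. Set

$$F_u=E_u(e_u)+\chi_1\cdot\big(G_u-E_u(e_u)\big).$$

The second term has zero 1-jet along y = 0. So (a) and (b) hold for u near u₀. Also F_u = G_u on a fixed neighbourhood of A_{u₀}, which contains A_u for u near u₀. This gives (c).

*Convexity.* By (a) and (b), F_u is a local diffeomorphism near L_{2R}. The structure $I_u=F_u^*i$ is integrable. It equals J_u at the points of L_{2R} and on 𝒩.

Choose a smooth function μ(u,z) ≥ 0 that vanishes near A and is positive on (D×L_{2R}) ∖ 𝒩. With the Euclidean gradient, set

$$T_u(z)=z+M\mu(u,z)\,r^2\,\nabla\varphi(z).$$

This map is tangent to the identity along y = 0, and along L_{2R} we have

$$\mathcal L_{I_u}(\varphi\circ T_u)=\mathcal L_{I_u}\varphi+M\mu|\nabla\varphi|^2\,\mathcal L_{J_u}(r^2).$$

Where μ|∇φ|² = 0, we are either in 𝒩 or at p. In both cases the Levi forms of φ for I_u and J_u agree, by (2). By (C), φ∘T_u is level-convex for I_u along L_{2R} when M is large.

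Replace I_u by its push-forward under T_u. Now φ is level-convex for I_u along L_{2R}. We still have I_u = J_u at the points of L_{2R} and near A.

*Gluing.* Near L_{2R}, put J_{u,s} = Π((1−s)J_u + sI_u). Along L_{2R}, its value is J_u and its first derivative is affine in s. By (2), φ is level-convex for all J_{u,s} on a fixed neighbourhood of L_{2R}. Moreover ∂_sJ_{u,s} = O(r).

Substitute s = tχ₂(x)τ(r), where χ₂ equals 1 near {|x| ≤ R} and is supported in {|x| < 2R}. The substitution changes first derivatives by O(r|ds|) = O(η). For small η we get a homotopy in 𝒜(φ) that is fixed near Λ and ends at I_u near L_R. ∎

**Lemma 6 (a barrier with a pole).** *For every small r₀ > 0 there is a smooth nondecreasing function ψ: (0,∞) → (−∞,0] such that ψ = 0 on [r₀,∞), ψ(r) → −∞ as r → 0, and φ + ψ(r) is level-convex for all J_u on {|x| ≤ R, 0 < r ≤ R}.*

*Proof.* Only the region r ≤ r₀ matters. Write J = J_u, ρ = φ + ψ(r), and q = ψ′ ≥ 0.

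Let v ≠ 0 satisfy dρ(v) = dρ(Jv) = 0. The sign of the Levi form depends only on the complex line through v. So we may assume that dr(Jv) = 0 and |v| = 1. Put a = dr(v). Then

$$|a|\le1,\qquad d\varphi(v)=-qa,\qquad d\varphi(Jv)=0.$$

The y-components of v and Jv have the form a·y/r + m and m′, with m and m′ orthogonal to y. Put N² = |m|² + |m′|². There are constants c₀, C > 0, independent of u and ψ, such that for small r:

- (i) ℒφ(v) ≥ c₀ − Cq²a², by level-convexity and (C);
- (ii) ℒr(v) ≥ N²/r − C, by (2);
- (iii) 1 ≤ C(a² + N²), because L_R is totally real;
- (iv) q²a² ≤ C(r² + N²).

To see (iv), write Jv = (w,m′), so that v = −J(w,0) − J(0,m′). By (5), dφ(J(w,0)) = O(r). Hence dφ(v) = O(r + |m′|).

By (3), (i) and (ii),

$$\mathcal L\rho(v)\ge c_0-Cq^2a^2+q'a^2+\frac{qN^2}{r}-Cq.$$

By (iv), one half of qN²/r is at least q³a²/(2Cr) − qr/2. By (iii), for r ≤ 1 we have Cq + qr/2 ≤ C′q(a² + N²), where C′ = C(C+1). For small r, the other half of qN²/r absorbs C′qN². With κ = 1/(4C), we obtain

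$$\mathcal L\rho(v)\ge c_0+a^2\Big(q'+\frac{2\kappa q^3}{r}-Cq^2-C'q\Big).$$

If r₀ is small, then κq³/r − Cq² − C′q ≥ −c₀/3 for all q ≥ 0 and r ≤ r₀. It therefore suffices to arrange

$$q'+\kappa q^3/r\ge-c_0/3.\tag{6}$$

For s > 0 put

$$q_s(r)=\big(\kappa\log(1+r^2/s^2)\big)^{-1/2}.$$

Then q_s′ = −κq_s³·r/(s²+r²) ≥ −κq_s³/r. Near r = 0 we have q_s ∼ s/(√κ·r), which is not integrable. As s → 0, q_s tends to 0 in C¹ on [r₀/2,r₀].

Let χ be a cutoff equal to 1 on (0,r₀/2] and to 0 on [r₀,∞). For small s, the function q = χq_s satisfies (6). Take $\psi(r)=-\int_r^\infty q$. ∎

## 5. Proof of Proposition A

Let J_u ∈ 𝒜(φ), u ∈ D, be integrable for u ∈ ∂D. Every deformation below preserves this property.

Suppose that the family is integrable near D×{φ ≤ a}, where a is a regular value. This holds trivially for a < min φ. Let c be the next critical value. We deform the family to be integrable near D×{φ ≤ c}. Local constructions are made simultaneously, in disjoint charts, at all critical points p of level c.

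**Step 1. Adapted charts.** Let J₀ be the structure at the centre of D. The Hessian of φ at p is J₀(p)-convex. By Takagi's normal form and a rescaling, there are J₀(p)-complex linear coordinates x + iy in which the quadratic part of φ is Σa_jx_j² + |y|². The Morse lemma with parameters gives a change of coordinates, tangent to the identity, after which φ = f(x) + |y|².

The group GL(2n,ℝ) fibres over the space of linear complex structures. So there are linear maps Γ_{u,t}, which we may take smooth in t, with Γ_{u,0} = id, that pull J_u(p) back to a path close to J_{(1−t)u}(p) with the same endpoints. By Lemma 4 we may assume that J_u(p) = i for all u.

Next put

$$\Gamma_u(x,y)=(x,0)+J_u(x,0)\cdot(y,0).$$

Then DΓ_u(0) = Id, and Γ_u pulls J_u back to i along y = 0. Apply Lemma 4 to (1−t)·id + tΓ_u. Afterwards J_u = i along y = 0 near p, so the chart is adapted for small R.

These deformations are pullbacks supported near p. They preserve integrability near {φ ≤ a} and over ∂D.

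**Step 2. Approaching the critical level.** Choose a function θ(x) with values in [0,1], equal to 1 near 0, supported in {|x| < R}, and equal to the square of a smooth nonnegative function. Choose h > 0 so small that:

- h|dθ| < |df| on supp dθ;
- [c−2h, c+h] contains neither max φ nor a critical value other than c.

We make the family integrable near {φ ≤ c − h/2}, preserving (5). There is nothing to do if a ≥ c − h/2.

Otherwise put λ_u = −de^{Kφ}∘J_u with K large, and let X_u be its Liouville field. Then dφ(X_u) > 0 away from the critical points. Choose ν ≥ 0, positive on [a, c−h/2] and compactly supported in the regular values below c. Let k_{u,t} be the flow of −ν(φ)X_u/dφ(X_u).

This flow maps level sets to level sets, so the pullbacks of J_u remain in 𝒜(φ). For large t it maps {φ ≤ c−h/2} into {φ ≤ a}, which gives the required integrability.

For any function μ we have $L_{\mu X_u}\lambda_u=\mu\lambda_u$. So the flow preserves λ_u up to a positive factor. Hence $d\varphi\circ k_{u,t}^*J_u$ is a multiple of dφ∘J_u, and (5) persists.

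**Step 3. The discs.** Reparametrise D so that J_u is integrable for u near ∂D. Apply Lemma 5 with

$$\Lambda=(\partial D\times W)\cup\big(D\times\{\varphi\le c-h/2\}\big).$$

Now there is one neighbourhood U of the union of {φ ≤ c−h/2} and the discs L_R on which all J_u are integrable. Condition (5) still holds.

**Step 4. Moving the critical sublevel set into U.** Work in the box Q = {|x| ≤ R, r ≤ R}. Let b(r) be nonincreasing, equal to h − Mr² near 0, equal to zero near R, and the square of a smooth nonnegative function. Put

$$\Theta=\theta(x)b(r),\qquad\alpha_t=\varphi-t\Theta\qquad(0\le t\le1).$$

Both θ and Θ have zero 2-jet wherever they vanish.

Along L_R, the differential dα_t does not depend on M, and

$$\mathcal L\alpha_t=\mathcal L(\varphi-th\theta)+Mt\theta\,\mathcal L(r^2).$$

Where tθ = 0, the function φ − thθ has the same 2-jet as φ. By (C), we can fix M so that α_t is level-convex along L_R for all t and u.

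Consider the compact set of triples (u,t,z) at which α_t is not level-convex for J_u. On this set, tΘ > 0 and r > 0. Choose δ ∈ (0,h/2) and a small r₀ > 0 so that tΘ > 2δ and r > r₀ on it. Require also that {|x| ≤ R, r ≤ r₀} ⊂ U.

With ψ from Lemma 6, put

$$\beta=\varphi-\delta+\psi(r),$$

with β = −∞ on L_R. Then:

- α_t is level-convex on {α_t ≥ β − δ}, because at a point of failure ψ = 0 and α_t < φ − 2δ = β − δ;
- β is level-convex on {β ≥ α_t − δ}, a compact set of pairs (t,z) that avoids L_R.

Choose K so that e^{Kα_t} and e^{Kβ} are J_u-convex on these respective sets, for all u.

Let m be a smooth convex function with m(s) = |s|/2 for |s| ≥ ε. Put max_ε(s₁,s₂) = (s₁+s₂)/2 + m(s₁−s₂). By (3), this regularised maximum preserves J-convexity. Define

$$\rho_t=K^{-1}\log\,\max\nolimits_\varepsilon\big(e^{K\alpha_t},e^{K\beta}\big).$$

Take ε so small that ρ_t = max(α_t,β) wherever |α_t − β| ≥ δ/2. Then ρ_t is smooth and level-convex for all J_u. It equals α_t near L_R. It equals φ where tΘ = 0, since there α_t ≥ β + δ. So ρ₀ = φ, and ρ_t extends by φ outside the boxes.

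The functions ρ_t have the same critical points as φ. Indeed, for r > 0 both α_t and β have positive r-derivative, and hence so does ρ_t. On L_R we have ρ_t = f − thθ, whose only critical point is 0 by the choice of h. Near p,

$$\rho_t=f(x)+(1+tM)r^2-th.$$

We claim that

$$\{\rho_1\le c-h\}\subset U.\tag{7}$$

Outside the boxes this is clear. Points of a box with r ≤ r₀ lie in U. At the remaining points ρ₁ ≥ β = φ − δ, so ρ₁ ≤ c − h implies φ < c − h/2.

**Step 5. Restoring the function.** Choose a smooth family of increasing diffeomorphisms γ_t of ℝ, supported in (c−2h, c+h), with γ₀ = id and γ_t(s) = s + th near s = c − th. Put σ_t = γ_t∘ρ_t.

Near ∂W and near the critical points of other levels, σ_t = φ. Near p, σ_t = f(x) + (1+tM)r².

We solve dσ_t(V_t) = −∂_tσ_t for a smooth vector field V_t. Near p take

$$V_t=-\frac{M}{2(1+tM)}\,y\cdot\partial_y.$$

Near ∂W and the other critical points take V_t = 0. Elsewhere dσ_t ≠ 0, and a partition of unity completes the construction.

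The flow H_t of V_t satisfies σ_t∘H_t = φ. Hence $H_t^*J_u\in\mathcal A(\varphi)$. By (7), H₁ maps {φ ≤ c} into U. So $H_1^*J_u$ is integrable near {φ ≤ c}, which completes the inductive step.

After finitely many steps, the family is integrable near {φ ≤ a} for some a above all critical values. There is an isotopy of embeddings W → W that starts at the identity, maps level sets to level sets preserving their order, and ends with image in {φ ≤ a}. Pulling back by it makes every J_u integrable on W. ∎

## 6. Proof of Proposition B

For a single Weinstein structure, a deformation to an almost complex one appears in [Gi]. For families and degenerate critical points we need a canonical deformation.

Condition (4) implies that B has no real eigenvalues, so Π(B) is defined. Let H be the Hessian of φ at a critical point. For commuting endomorphisms B and B′, put

$$P(B,B')(v)=H(Bv,B'v)-H(v,BB'v).$$

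In local coordinates,

$$\omega_B(v,w)=D^2\varphi(Bv,w)-D^2\varphi(v,Bw)+O\big(|d\varphi|\,|DB|\,|v|\,|w|\big).\tag{8}$$

So at the critical point, (4) says that P(B,B) is positive definite.

**Lemma 7.** *Suppose P(B,B) > 0. Put J = Π(B) and B_s = (1−s)B + sJ. Then P(B_s,B_s) > 0 for 0 ≤ s ≤ 1.*

*Proof.* Extend H complex bilinearly. For a real vector v ≠ 0, put

$$\xi_t=e^{itB}(v-iJv),\qquad \ell(t)=H(\xi_t,\bar\xi_t).$$

The vector v − iJv lies in the sum of the generalized eigenspaces of B with eigenvalues in the upper half plane. So ℓ(t) → 0 as t → +∞. Differentiating twice gives

$$\ell''(t)=2P(B,B)(\operatorname{Re}\xi_t)+2P(B,B)(\operatorname{Im}\xi_t)>0.$$

A strictly convex function that tends to 0 at +∞ is positive and has negative derivative. We compute

$$\ell(0)=P(J,J)(v),\qquad \ell'(0)=-2P(B,J)(v).$$

So P(J,J) and P(B,J) are positive definite. Finally,

$$P(B_s,B_s)=(1-s)^2P(B,B)+2s(1-s)P(B,J)+s^2P(J,J).\qquad∎$$

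Now let B_u, u ∈ D, satisfy (4), with B_u² = −1 for u near ∂D.

Near each critical point, replace B_u by (1−s)B_u + sΠ(B_u), where s = tτ(|z|). The derivative of this field is O(η/|z|) for |z| ≤ η, and dφ = O(|z|). By (8) and Lemma 7, condition (4) is preserved for small η. The homotopy is constant where B_u² = −1. So we may assume that B_u² = −1 on an open neighbourhood 𝒩 of

$$\Lambda=(\partial D\times W)\cup(D\times\operatorname{Crit}\varphi).$$

From now on we keep λ = λ_{B_u} and ω = dλ fixed.

Away from the critical points, dφ(X) > 0. Hence ξ = ker dφ ∩ ker λ is a symplectic subbundle of corank 2. We define an ω-compatible structure J\* there. On ξ, use polar decomposition with respect to a fixed metric. On the ω-orthogonal plane, which contains X, require dφ∘J\* = −λ and λ∘J\* = dφ. This is compatible because ω(X,J\*X) = dφ(X) > 0.

For a tame structure J, the equation dφ∘J = −λ says that dφ + iλ is J-complex linear. This form is also J\*-complex linear. In the chart (Q4), the equation therefore becomes the linear condition (dφ + iλ)∘S(J) = 0.

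Choose a cutoff μ(u,z) supported in 𝒩 and equal to 1 near Λ. Define J_u by S(J_u) = μS(B_u) away from the critical points, and by J_u = B_u near them. Then J_u is an ω-tame almost complex structure with dφ∘J_u = −λ.

Along the segment from B_u to J_u the form λ is constant, so (4) holds. This homotopy is fixed over ∂D. ∎

This completes the proof of Theorem 2.

## 7. Proof of Theorem 1

By Theorem 2, it remains to show that forgetting g is a weak equivalence Wein(𝓕_gM) → Wein_CE. This needs an argument, because the tensor in (Q5) cannot always be chosen continuously in families. We change the function instead.

**Lemma 8.** *Let (ω_u,X_u,φ_u), u ∈ D, be a continuous family in Wein_CE. There are continuous families of functions φ′_u ∈ 𝓕 and positive tensors g′_u with dφ′_u = g′_u(X_u,·).*

*Proof.* For fixed X_u, the conditions on (φ′_u,g′_u) are convex. So it suffices to work near one parameter u₀. Write φ₀ = φ_{u₀}, choose g₀ for it by (Q5), and put Y_u = g₀(X_u,·). Then Y_{u₀} = dφ₀.

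Near a critical point of φ₀, choose coordinates (w,z) ∈ ℝ^{2n−1}×ℝ with

$$\varphi_0=\tfrac12\sum\epsilon_jw_j^2+e(z),\qquad\epsilon_j=\pm1.$$

Write Y_u = ΣY_{u,j}dw_j + Y_{u,0}dz. For u near u₀, the functions w′_j = ε_jY_{u,j} and z are coordinates on a fixed neighbourhood of the point. Hadamard's lemma in these coordinates gives

$$Y_{u,0}=e_u(z)+\sum b_{u,j}Y_{u,j}.$$

Here e_u and b_{u,j} depend continuously on u, with e_{u₀} = de/dz and b_{u₀,j} = 0. Put

$$\varphi'_u=\tfrac12\sum\epsilon_j(w'_j)^2+e(0)+\int_0^ze_u.$$

Then

$$d\varphi'_u=\sum Y_{u,j}\,(dw'_j-b_{u,j}\,dz)+Y_{u,0}\,dz=M_uY_u,$$

where M_u is a continuous family of endomorphisms of the cotangent bundle with M_{u₀} = Id. So g′_u(v,·) = M_u g₀(v,·) solves the equation near this critical point.

Patch these local pairs with (φ₀,g₀) by a fixed cutoff. The error E_u = dφ′_u − g′_u(X_u,·) tends to 0 as u → u₀. It vanishes on a fixed neighbourhood of Crit φ₀, and outside this neighbourhood X_u ≠ 0 for u near u₀. Remove the error by adding to g′_u the tensor

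$$(v,v')\mapsto\langle v,X_u\rangle\,E_u(v')/|X_u|^2.$$

For u near u₀, the tensor g′_u is positive and φ′_u ∈ 𝓕. ∎

Whenever dφ = g(X,·) with g positive, the partial derivatives of φ and the components of X generate the same ideal of germs at every point. A critical point is nondegenerate or of birth–death type exactly when this ideal has codimension 1 or 2, respectively. So every function related to X_u by a positive tensor is generalized Morse. By (Q5) and convexity, this applies to

$$\varphi_u^s=(1-s)\varphi_u+s\varphi'_u,\qquad0\le s\le1.$$

Now take a family D → Wein_CE with a continuous lift g_u over ∂D. Then (ω_u,X_u,φ_u^s) is a homotopy in Wein_CE. Over ∂D it is lifted by (1−s)g_u + sg′_u. At s = 1 this lift extends over D as g′_u. Hence the forgetful map is a weak equivalence, and Theorem 1 follows. ∎
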